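# Bilinear forms with Kloosterman sums beyond the 3/4 barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bilinear forms $\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_n\mathrm{Kl}_2(amn;p)$ with arbitrary coefficients and prime modulus $p$. Kowalski, Michel and Sawin obtained a power saving for $MN\ge p^{3/4+\varepsilon}$, a range believed to be a barrier. We obtain one for $MN\ge p^{35/47+\varepsilon}$. For $M,N\asymp\sqrt p$ we save $p^{-1/16+o(1)}$, twice the best previous exponent. We also obtain a power saving when $m$ runs over an arbitrary set of size $p^{\varepsilon}$ and $n$ over an interval slightly shorter than $\sqrt p$. We give applications to Kloosterman sums at prime arguments and to the second moment of twisted modular $L$-functions.

## 1. Introduction

Let $p$ be a large prime. Put $e(t)=e^{2\pi it}$, $e_p(x)=e(x/p)$ and
$$K(x)=\mathrm{Kl}_2(x;p)=\frac1{\sqrt p}\sum_{y\in\mathbb F_p^*}e_p(y+x/y).$$
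Quotients inside $e_p$ and $K$ are taken in $\mathbb F_p$. The function $K$ is real, and $|K|\le2$ by Weil's bound.

An *interval of length $N$* is a set of $N$ consecutive integers. Let $\mathcal M\subseteq\mathbb F_p^*$ have $M$ elements, and let $\mathcal N$ be an interval of length $N<p$. Let $\Delta(\mathcal M,\mathcal N)$ be the least number such that
$$\Big|\sum_{m\in\mathcal M}\sum_{n\in\mathcal N}\alpha_m\beta_nK(amn)\Big|\le\Delta(\mathcal M,\mathcal N)\,\|\alpha\|_2\|\beta\|_2$$
for all $a\in\mathbb F_p^*$ and all complex $\alpha,\beta$. We write $\Delta(M,N)$ when $\mathcal M=[1,M]$ and $\mathcal N=[1,N]$.

The trivial bound is $\Delta\le2\sqrt{MN}$. Completion gives $\Delta^2\ll N+M\sqrt p$, which is nontrivial only for $N>\sqrt p$. There are two main questions: how short can the variables be, and how much can be saved in the critical range $M,N\asymp\sqrt p$?

### Previous results

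*The range.* Kowalski, Michel and Sawin [KMS2, Theorem 1.2] proved a power saving when
$$M,N\ge p^{\varepsilon},\qquad MN\ge p^{3/4+\varepsilon}.\tag{1.1}$$
They note that this condition "is believed to be a barrier", analogous to the exponent $1/4$ in Burgess's bound. Pascadi [P] met the same limit in a different, conditional approach. Blomer and Pascadi [BP] cite $M=N>p^{3/8}$ as the record.

*Arbitrary sets.* Banks and Shparlinski [BS] bounded the multiplicative energy of an interval and an arbitrary set, and used this to treat arbitrary $\mathcal M$ when $\beta_n=1$. Fouvry, Kowalski, Michel and Sawin [FKMS] reached the range (1.1) for arbitrary $\mathcal M$, arbitrary $\beta$, and a wide class of trace functions. For $N\le\sqrt p$ this requires $M>p^{1/4}$.

*The saving.* For $M,N\asymp\sqrt p$, the saving $p^{-1/64}$ of [KMS1] was improved to $p^{-1/32}$ in [BP].

### New results

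**Theorem 1.** *For every $\varepsilon>0$ there is $\delta>0$ such that*
$$\Delta(M,N)\ll_\varepsilon\sqrt{MN}\,p^{-\delta}$$
*whenever $p^\varepsilon\le M,N<p$ and $MN\ge p^{35/47+\varepsilon}$.*

Here $35/47=3/4-1/188$. In particular $M=N\ge p^{35/94+\varepsilon}$ is admissible, and $35/94<3/8$.

**Theorem 2.** *If $\mathcal M\subseteq[1,p-1]$ is an interval, then*
$$\Delta(\mathcal M,\mathcal N)\le p^{o(1)}\big(N^{1/2}+M^{3/8}N^{1/4}p^{1/8}+M^{1/4}p^{5/16}+M^{1/2}p^{3/16}\big).$$
*In particular, $\Delta(\mathcal M,\mathcal N)\le p^{1/2-1/16+o(1)}$ when $M,N\ll\sqrt p$.*

**Theorem 3.** *Let $0<\mu\le1/4$. For every set $\mathcal M\subseteq\mathbb F_p^*$ with $M\ge p^\mu$ and every interval $\mathcal N$ with $p^{1/2-\mu^2/15}\le N<p$,*
$$\Delta(\mathcal M,\mathcal N)\ll_\mu\sqrt{MN}\,p^{-\mu^2/420}.$$

The exponent $3/4$ was also the limit for power savings in sums of Kloosterman sums over primes [FKM1, BFKMM2]. We lower it to $141/196=0.7193\ldots$

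**Corollary 4.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for $a\in\mathbb F_p^*$ and $p^{141/196+\varepsilon}\le X\le p$,*
$$\sum_{q\le X,\ q\ \mathrm{prime}}K(aq)\ll_\varepsilon Xp^{-\delta}.$$

**Corollary 5.** *Let $f,g$ be fixed cuspidal Hecke eigenforms of level one, both holomorphic or both Maass, whose root numbers have product $1$. Then*
$$\frac1{p-2}\sum_{\chi\ne\chi_0}L(\tfrac12,f\otimes\chi)\overline{L(\tfrac12,g\otimes\chi)}=\mathrm{MT}+O\big(p^{-1/36+o(1)}\big).$$
*The sum is over nonprincipal characters modulo $p$. The main term is that of [BFKMM1, Theorem 1.3]: it equals $2L(1,f\otimes g)/\zeta(2)$ if $f\ne g$, and is a linear polynomial in $\log p$ if $f=g$.*

The earlier exponents were $1/144$ in [BFKMM1, KMS1] and $1/90$ in [BP].

All our results concern classical Kloosterman sums to prime moduli. We do not treat the composite moduli of [BP] or the more general kernels of [KMS2, FKMS].

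### The method

We do not use the "shift by $ab$" that underlies (1.1). After Cauchy's inequality and completion, a classical identity leads to the sums
$$\frac1H\sum_{0<|h|\le H}e_p\Big(\frac{m+m'}h\Big)K\Big(\frac{mm'}{h^2}\Big),\qquad H\asymp p/N.$$
The sum $s=m+m'$ appears only in a linear phase, while the product $u=mm'$ almost determines the pair. We therefore take a maximum over $s$ and let $u$ run freely.

The maximum is cheap, because one can group tuples of $h$'s into classes on which the phase is constant (Section 3). One such maximal inequality gives Theorem 2. For Theorem 1 we complete a second time, in $u$, and the same structure reappears.

Removing a phase inside a high moment is in the spirit of work on mixed character sums, such as [HP]. The average over dilates in Section 5 is in the spirit of Burgess's method.

## 2. Tools

Implied constants may depend on $\ell$, $\mu$ and $\varepsilon$. Besides Weil's bound and the divisor bound, Theorems 1–3 use three published results.

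**(A) Sums of products** ([FKM2, Corollary 1.6], resting on work of Deligne and Katz). If some value occurs an odd number of times among $t_1,\dots,t_k\in\mathbb F_p^*$, then
$$\sum_{u\in\mathbb F_p}K(t_1u)\cdots K(t_ku)\ll_k\sqrt p.$$

**(B) Fourth moments** ([ACZ, Theorem 2]). For an interval $I\subseteq[1,p-1]$,
$$\frac1{p-1}\sum_{\chi\neq\chi_0}\Big|\sum_{x\in I}\chi(x)\Big|^4\le|I|^2p^{o(1)}.$$
Hence $x_1x_2\equiv x_3x_4\pmod p$ has $O(|I|^4/p+|I|^2p^{o(1)})$ solutions in $I$.

**(C) Intervals and arbitrary sets** ([BS, Theorem 2.1]). Let $H<p$, and let $\mathcal X\subseteq\mathbb F_p^*$ satisfy $|\mathcal X|<p^{1/3}$. The number $J(H,\mathcal X)$ of solutions of $xh'\equiv x'h\pmod p$ with $x,x'\in\mathcal X$ and $1\le h,h'\le H$ satisfies
$$J(H,\mathcal X)\ll H^2|\mathcal X|^2/p+H|\mathcal X|p^{o(1)}+|\mathcal X|^2.$$

We also use the fact that the squared operator norm of a matrix is subadditive when its rows, or its columns, are partitioned.

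**Lemma 2.1.** *For $m,m'\in\mathbb F_p^*$ and $h\in\mathbb F_p$,*
$$1+\sum_{n\in\mathbb F_p}K(mn)K(m'n)e_p(-hn)=\begin{cases}p\,\mathbf 1_{m=m'},&h=0,\\[2pt] \sqrt p\;e_p\big(\frac{m+m'}h\big)K\big(\frac{mm'}{h^2}\big),&h\ne0.\end{cases}$$

*Proof.* We have $K(mn)=p^{-1/2}\sum_{x\ne0}e_p(nx+m/x)$. So the sum over $n$ equals
$$\sum_{x+y=h,\ xy\ne0}e_p(m/x+m'/y).$$
This settles the case $h=0$. For $h\ne0$, the ratio $v=y/x$ runs over $\mathbb F_p\setminus\{0,-1\}$, and
$$\frac mx+\frac{m'}y=\frac{m+m'+mv+m'/v}h.$$
The missing term $v=-1$ would contribute $1$. ∎

**Lemma 2.2.** *Let $\mathcal N=\{n_0+1,\dots,n_0+N\}$, and let $B\ge1$ be an integer with $2BN\le p$. Put $H=\lfloor p/(2BN)\rfloor$ and*
$$T(s,u)=\sum_{0<|h|\le H}\frac{H-|h|}{H^2}\cdot\frac1B\sum_{b=1}^Be_p\Big(bhn_0+\frac s{bh}\Big)K\Big(\frac u{b^2h^2}\Big).\tag{2.1}$$
*Then for every $\alpha:\mathbb F_p^*\to\mathbb C$,*
$$\sum_{n\in\mathcal N}\Big|\sum_m\alpha_mK(mn)\Big|^2\ll BN\|\alpha\|_2^2+\sqrt p\sum_{m,m'}\big|\alpha_m\alpha_{m'}T(m+m',mm')\big|.\tag{2.2}$$
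*Consequently, the squared operator norm of $(K(amn))_{m\in\mathcal M,\,n\in\mathcal N}$ is*
$$\ll BN+\sqrt p\,\Big(\sum_{m,m'\in\mathcal M}\big|T(a(m+m'),a^2mm')\big|^2\Big)^{1/2}.\tag{2.3}$$

*Proof.* Consider the Fejér kernel
$$F(x)=\Big|\frac1H\sum_{j=1}^{H}e_p(jx)\Big|^2=\sum_{|h|\le H}\frac{H-|h|}{H^2}e_p(-hx).$$
It is at least $4/\pi^2$ when $|x|\le p/(2H)$. Thus $w(n)=B^{-1}\sum_{b\le B}F(b(n-n_0))$ is nonnegative, and $w\gg1$ on $\mathcal N$.

For $h\ne0$ we have $0<|bh|<p$. Lemma 2.1 therefore gives
$$\sum_{n\in\mathbb F_p}w(n)\Big|\sum_m\alpha_mK(mn)\Big|^2=\frac pH\|\alpha\|_2^2-w(0)\Big|\sum_m\alpha_m\Big|^2+\sqrt p\sum_{m,m'}\alpha_m\overline{\alpha_{m'}}\,T(m+m',mm').$$
Dropping the middle term proves (2.2). Applying (2.2) on $a\mathcal M$ and using Cauchy's inequality proves (2.3). ∎

## 3. Maximal inequalities

Let $H$ be an integer with $1\le H<p/2$, and let $\mathcal H=\{h\in\mathbb Z:0<|h|\le H\}$. A *dual sum of length $H$* is a function
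$$T(s,u)=\sum_{h\in\mathcal H}c_h\,e_p(s/h)K(u/h^2),\qquad |c_h|\le1/H,$$
whose coefficients do not depend on $s$ or $u$. The sum (2.1) with $B=1$ is an example. We begin with three simple devices.

**Orthogonality.** Fix $\ell\ge1$. For $\mathbf h\in\mathcal H^\ell$ put $K_{\mathbf h}(u)=\prod_iK(u/h_i^2)$. Given coefficients $|\gamma_{\mathbf h}|\le H^{-\ell}$ and a set $\mathcal C\subseteq\mathcal H^\ell$, put
$$A_{\mathcal C}(u)=\sum_{\mathbf h\in\mathcal C}\gamma_{\mathbf h}K_{\mathbf h}(u).$$
If $\mathcal C$ runs over disjoint sets, each with at most $G$ elements, then
$$\sum_{\mathcal C}\sum_{u\in\mathbb F_p}|A_{\mathcal C}(u)|^2\ll H^{-\ell}\big(G\sqrt p+p\big).\tag{3.1}$$

To see this, expand the squares. There are $O(GH^\ell)$ pairs $(\mathbf h,\mathbf h')$. By (A), each contributes $O(H^{-2\ell}\sqrt p)$ unless its $2\ell$ entries can be matched in pairs that agree up to sign. There are $O(H^\ell)$ such exceptions in total, and each contributes $O(H^{-2\ell}p)$.

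**Cutting.** A partition of $\mathcal H^\ell$ into at most $R$ classes can be refined to a partition into $O(R)$ classes, each of size at most $\lceil H^\ell/R\rceil$. Simply cut each class into pieces of that size and at most one smaller piece.

**Freezing the phase.** Let $a\in\mathbb F_p^*$, and let $s=s_0+t$ run over an interval, with $0\le t<R$. Define $\theta_{\mathbf h}\in[0,1)$ by $p\theta_{\mathbf h}\equiv a\sum_i1/h_i\pmod p$. Write $R\theta_{\mathbf h}=r_{\mathbf h}+\xi_{\mathbf h}$ with $r_{\mathbf h}\in\mathbb Z$ and $0\le\xi_{\mathbf h}<1$. Put $\mathcal C_r=\{\mathbf h:r_{\mathbf h}=r\}$ for $0\le r<R$.

Expand $T(as,u)^\ell$, and then expand $e(t\xi_{\mathbf h}/R)$ as a power series. Cauchy's inequality gives
$$|T(as,u)|^{2\ell}\le e^{2\pi}\sum_{k\ge0}\frac{(2\pi)^k}{k!}\Big|\sum_{r=0}^{R-1}e(tr/R)A^{(k)}_{\mathcal C_r}(u)\Big|^2.\tag{3.2}$$
Here $A^{(k)}$ has coefficients $\gamma_{\mathbf h}=\xi_{\mathbf h}^k\,e(s_0\theta_{\mathbf h})\prod_ic_{h_i}$. They are bounded by $H^{-\ell}$ and do not depend on $t$ or $u$. Our estimates will be uniform in such coefficients, so when using (3.2) we fix $k$ and omit it from the notation.

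**Proposition 3.1.** *For a dual sum of length $H$ and any fixed $\ell\ge1$,*
$$\sum_{u\in\mathbb F_p}\max_{s\in\mathbb F_p}|T(s,u)|^{2\ell}\ll\sqrt p+p^2H^{-\ell}.\tag{3.3}$$
*Moreover,*
$$\sum_{u\in\mathbb F_p}\max_{r,s\in\mathbb F_p}\Big|\sum_{h\in\mathcal H}c_he_p(rh+s/h)K(u/h^2)\Big|^{2\ell}\ll\sqrt p+p^2H^{1-\ell}.\tag{3.4}$$

*Proof.* Partition $\mathcal H^\ell$ into $R=p$ classes according to the value of $\sum_i1/h_i\in\mathbb F_p$, and then cut. In the expansion of $T(s,u)^\ell$, the phase is constant on each class. With $\gamma_{\mathbf h}=\prod_i c_{h_i}$ we get
$$\max_s|T(s,u)|^{2\ell}\le\Big(\sum_{\mathcal C}|A_{\mathcal C}(u)|\Big)^2\ll R\sum_{\mathcal C}|A_{\mathcal C}(u)|^2.$$
By (3.1) with $G=\lceil H^\ell/R\rceil$, the sum over $u$ is $O(\sqrt p+pRH^{-\ell})$. This proves (3.3).

For (3.4), also sort by the integer $\sum_ih_i$. The same argument then applies with $R=(2\ell H+1)p$. ∎

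**Proposition 3.2.** *Let $T$ be a dual sum of length $H$, let $a\in\mathbb F_p^*$, and let $\mathcal S$ be an interval of length $R$. For each $u\in\mathbb F_p$, let $\mathcal S_u\subseteq\mathcal S$ have at most $Z$ elements, where $Z\ge1$. Then*
$$\sum_{u\in\mathbb F_p}\sum_{s\in\mathcal S_u}|T(as,u)|^4\ll Z\sqrt p+pR/H^2.$$

*Proof.* Use (3.2) with $\ell=2$, and put $G=\lceil ZH^2/R\rceil$. Call $\mathcal C_r$ *light* if $|\mathcal C_r|\le G$, and *heavy* otherwise. Split the sum over $r$ accordingly.

For the light classes, extend the sum over $s$ to all of $\mathcal S$. By Parseval's identity modulo $R$, their contribution for a given $u$ is $O\big(R\sum_{\mathcal C\text{ light}}|A_{\mathcal C}(u)|^2\big)$.

There are at most $4H^2/G$ heavy classes. Cut them into at most $8H^2/G\le 8R/Z$ pieces of size at most $G$. By Cauchy's inequality, each $s\in\mathcal S_u$ contributes $O\big((R/Z)\sum_{\mathcal C}|A_{\mathcal C}(u)|^2\big)$, where $\mathcal C$ runs over these pieces. There are at most $Z$ values of $s$.

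In both cases we obtain $O\big(R\sum_{\mathcal C}|A_{\mathcal C}(u)|^2\big)$, with disjoint sets of size at most $G$. By (3.1), the sum over $u$ is
$$\ll RH^{-2}(G\sqrt p+p)\ll Z\sqrt p+pR/H^2.\qquad∎$$

In the last inequality, $u$ is restricted to an interval. The factor in parentheses below comes from the second completion, and it is what takes us past $3/4$.

**Proposition 3.3.** *Let $T$ be a dual sum of length $H\gg\sqrt p$, and let $a\in\mathbb F_p^*$. Let $\mathcal S$ and $\mathcal Y$ be intervals of lengths $R\ll H$ and $Y\le p/2$. For any fixed $\ell\ge1$,*
$$\sum_{u\in\mathcal Y}\max_{s\in\mathcal S}|T(as,a^2u)|^2\ll\frac{RY}H+p^{1/2+o(1)}\bigg(\frac R{\sqrt p}+pR\Big(\frac Yp\Big)^\ell\bigg)^{1/(2\ell)}.$$

*Proof.* Use (3.2) for $|T|^2$, that is, with tuples of length one. Then cut and apply Cauchy's inequality. It suffices to bound
$$W=R\sum_{\mathcal C}\sum_{u\in\mathcal Y}\Big|\sum_{h\in\mathcal C}\gamma_hK(a^2u/h^2)\Big|^2,$$
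where $|\gamma_h|\le1/H$ and the sets $\mathcal C$ partition $\mathcal H$ into classes of size $O(H/R)$. Let $\Omega$ be the set of pairs $(h,h')$ lying in a common class. Then $|\Omega|\ll H^2/R$.

For each $\mathcal C$, apply (2.2) with $B=1$ to the interval $\mathcal Y$ and the coefficients
$$\alpha_m=\sum_{h\in\mathcal C,\ a^2/h^2=m}\gamma_h.$$
Each $m$ arises from at most two values of $h$. The resulting dual sum $T_1$ has length $\lfloor p/(2Y)\rfloor\asymp p/Y$, and it depends only on $\mathcal Y$. Writing $U(v)=\max_s|T_1(s,v)|$, we obtain
$$W\ll\frac{RY}H+\frac{R\sqrt p}{H^2}\sum_{(h,h')\in\Omega}U\Big(\frac{a^4}{(hh')^2}\Big).\tag{3.5}$$

A value of $a^4/(hh')^2$ determines $hh'$ modulo $p$ up to sign, and $0<|hh'|\le H^2$. Since $H^2\gg p$, the divisor bound shows that each value arises from at most $H^2p^{-1+o(1)}$ pairs. By Hölder's inequality and (3.3), the sum in (3.5) is at most
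$$p^{o(1)}\Big(\frac{H^2}R\Big)^{1-1/(2\ell)}\bigg(\frac{H^2}p\Big(\sqrt p+p^2(Y/p)^\ell\Big)\bigg)^{1/(2\ell)}.$$
Substituting this into (3.5) completes the proof. ∎

## 4. The square-root range: proof of Theorem 2

After splitting $\mathcal N$ in two if necessary, we may assume $N\le p/2$. Apply (2.3) with $B=1$, so that $H\asymp p/N$. We must bound
$$V=\sum_{m,m'\in\mathcal M}|T(a(m+m'),a^2mm')|^2.$$

Let $\nu(u)$ be the number of pairs $(m,m')\in\mathcal M^2$ with $a^2mm'=u$ in $\mathbb F_p$. By (B),
$$E:=\sum_u\nu(u)^2\le p^{o(1)}(M^2+M^4/p).$$
For $Z=1,2,4,\dots$, let $\mathcal P_Z$ be the set of pairs with $Z/2<\nu(a^2mm')\le Z$. Only $O(\log p)$ of these sets are nonempty, and
$$|\mathcal P_Z|\le\min(M^2,2E/Z).$$

The integers $s=m+m'$ lie in an interval of length $2M$. Each $(s,u)$ comes from at most two pairs. Within $\mathcal P_Z$, each $u$ occurs with at most $Z$ values of $s$. By Cauchy's inequality and Proposition 3.2, the contribution of $\mathcal P_Z$ to $V$ is
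$$\ll|\mathcal P_Z|^{1/2}\Big(Z\sqrt p+\frac{pM}{H^2}\Big)^{1/2}\ll\Big(E\sqrt p+\frac{M^3N^2}p\Big)^{1/2}.$$
This is uniform in $a$. Inserting it in (2.3) gives
$$\Delta(\mathcal M,\mathcal N)^8\le p^{o(1)}\big(N^4+pM^3N^2+p^{5/2}M^2+p^{3/2}M^4\big).\qquad∎$$

## 5. Arbitrary sets: proof of Theorem 3

When $\mathcal M$ is small, there are too few products $mm'$ for Proposition 3.1 to be useful directly. Taking $B>1$ in Lemma 2.2 factors the dual variable as $bh$. We can then absorb $h$ into the product.

**Proposition 5.1.** *Let $\ell\ge2$ and $B\ge1$ be integers with $2BN\le p$, and put $H=\lfloor p/(2BN)\rfloor$. Assume one of the following:*

- *$B^{\ell-1}\ge p^{3/2}$;*
- *$\mathcal N=[1,N]$ and $B^\ell\ge p^{3/2}$.*

*Let $\rho$ be the probability distribution of $mm'/h^2\in\mathbb F_p^*$, where $m,m'\in\mathcal M$ and $h\in[1,H]$ are uniform and independent. Then*
$$\frac{\Delta(\mathcal M,\mathcal N)^2}{MN}\ll\frac BM+\frac{\sqrt p}N\big(\sqrt p\,\|\rho\|_2^2\big)^{1/(2\ell)},\qquad\text{where }\|\rho\|_2^2=\sum_v\rho(v)^2.$$

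*Proof.* Put
$$U(v)=\max_{r,s\in\mathbb F_p}\Big|\frac1B\sum_{b=1}^Be_p(rb+s/b)K(v/b^2)\Big|.$$
Under the second hypothesis $n_0=0$, and we restrict the maximum to $r=0$. In either case, Proposition 3.1 gives $\sum_vU(v)^{2\ell}\ll\sqrt p$.

The sum (2.1) satisfies $|T(s,u)|\le\frac2H\sum_{h=1}^HU(u/h^2)$. So (2.3) and Cauchy's inequality give
$$\Delta(\mathcal M,\mathcal N)^2\ll BN+\sqrt p\,M\max_{a\ne0}\Big(\sum_v\rho(v)U(a^2v)^2\Big)^{1/2}.$$
Finally, by Hölder's inequality,
$$\sum_v\rho(v)U(a^2v)^2\le\Big(\sum_v\rho(v)\Big)^{1-2/\ell}\Big(\sum_v\rho(v)^2\Big)^{1/\ell}\Big(\sum_vU(v)^{2\ell}\Big)^{1/\ell}.\qquad∎$$

*Proof of Theorem 3.* Put $\lambda=\mu^2/15$. By subadditivity of $\Delta^2$, we may cut $\mathcal M$ and $\mathcal N$ into pieces and assume $M\asymp p^\mu$ and $N\asymp p^{1/2-\lambda}$. Take
$$B=\lceil p^{\mu/2}\rceil,\qquad \ell=1+\lceil3/\mu\rceil.$$
Then $B^{\ell-1}\ge p^{3/2}$ and $2\ell\le7/\mu$. Also $H\asymp p^{1/2+\lambda-\mu/2}$, so $M\ll H$ and $HM\ll p$.

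The distribution $\rho$ is an average of multiplicative translates of the distribution of $m/h^2$. Hence $(HM)^2\|\rho\|_2^2$ is at most the number of solutions of
$$mh'^2=m'h^2\ \text{ in }\mathbb F_p,\qquad m,m'\in\mathcal M,\quad1\le h,h'\le H.$$

Fix a quadratic nonresidue $g$. For $i=0,1$ let $\mathcal X_i=\{x:g^ix^2\in\mathcal M\}$, so that $|\mathcal X_i|\le2M<p^{1/3}$. Given a solution, write $m=g^ix^2$ and put $x'=xh'/h$. Then $m'=g^ix'^2$, so $x'\in\mathcal X_i$. By (C), the number of solutions is at most
$$J(H,\mathcal X_0)+J(H,\mathcal X_1)\le HMp^{o(1)}.$$

Thus $\sqrt p\,\|\rho\|_2^2\le p^{-\mu/2-\lambda+o(1)}\ll p^{-\mu/2}$. Proposition 5.1 now gives
$$\frac{\Delta(\mathcal M,\mathcal N)^2}{MN}\ll p^{-\mu/2}+p^{\mu^2/15-\mu^2/14}\ll p^{-\mu^2/210}.\qquad∎$$

## 6. Beyond 3/4: proof of Theorem 1

**Proposition 6.1.** *Let $M,N\le\sqrt p$, and let $L$ be an integer with $1\le L\le\sqrt M$. Then*
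$$\Delta(M,N)^4\le p^{o(1)}\Big(L^2N^2+\frac{M^3N}L+L^3\big(p^{35/24}M^{1/12}+p^{13/12}M^{13/12}\big)\Big).$$

*Proof.* Choose $a$ attaining $\Delta(M,N)$. Split $(0,M]$ into $L$ equal parts, and apply (2.3) with $B=1$ to each part. The dual sum $T$ is the same for all parts, and its length is $H\asymp p/N\ge\sqrt p$. By subadditivity and Cauchy's inequality,
$$\Delta(M,N)^4\ll L^2N^2+pLV,\qquad V=\sum_{\substack{m,m'\le M\\|m-m'|\le M/L}}|T(a(m+m'),a^2mm')|^2.\tag{6.1}$$

Cover the range of $s=m+m'$ by $O(L^2)$ intervals $\mathcal S$ of length $R=\lceil M/L^2\rceil$. We have
$$4mm'=s^2-(m-m')^2.$$
So for $s$ in a given $\mathcal S$, the integer $u=mm'$ lies in a range of length $O(MR+M^2/L^2)=O(M^2/L^2)$. Cover that range by $O(1)$ intervals $\mathcal Y$ of length $Y=\lceil M^2/(4L^2)\rceil\le p/2$.

By the divisor bound, each integer $u$ arises from at most $p^{o(1)}$ pairs $(m,m')$. Therefore
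$$V\le p^{o(1)}L^2\max_{\mathcal S,\mathcal Y}\ \sum_{u\in\mathcal Y}\max_{s\in\mathcal S}|T(as,a^2u)|^2.$$
Now $R\ll M/L^2\ll H$ and $Y\ll M^2/L^2$. Proposition 3.3 with $\ell=6$ gives
$$V\le p^{o(1)}\bigg(\frac{M^3N}{pL^2}+L^2\sqrt p\,\Big(\frac M{\sqrt p}+\frac{M^{13}}{p^5}\Big)^{1/12}\bigg).$$
Insert this in (6.1). ∎

*Proof of Theorem 1.* By symmetry, assume $M\le N$. If $N>\sqrt p$, apply Theorem 3 with $\mu=\min(\varepsilon,1/4)$.

Otherwise put $X=MN$, so that $M\le X^{1/2}$. Proposition 6.1 gives
$$\frac{\Delta(M,N)^4}{X^2}\le p^{o(1)}\bigg(\frac{L^2}{M^2}+\frac1L+L^3\Big(\frac{p^{35}}{X^{47}}\Big)^{1/24}+L^3\Big(\frac{p^{26}}{X^{35}}\Big)^{1/24}\bigg).$$
We have $X\ge p^{35/47+\varepsilon}$ and $26/35<35/47$. So each of the last two terms is at most $L^3p^{-\varepsilon}$. Take $L=\lfloor p^{\varepsilon/4}\rfloor$, which is at most $\sqrt M$. The right-hand side is then at most $p^{-\varepsilon/4+o(1)}$. ∎

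## 7. Applications

### 7.1. Sums over primes

Put $x_0=141/196$. For unbalanced forms, Proposition 5.1 goes further than Theorem 1.

**Lemma 7.1.** *Suppose that $M\ge p^\varepsilon$, $M^2\ll N<p$ and $MN\ge p^{x_0+\varepsilon}$. Then $\Delta(M,N)\ll\sqrt{MN}\,p^{-\delta}$ for some $\delta=\delta(\varepsilon)>0$.*

*Proof.* By Theorem 3 we may assume $N\le\sqrt p$, and then $M\ge p^{43/196}$. Apply the second case of Proposition 5.1 with $\ell=7$ and $B=\lceil p^{3/14}\rceil$. Then $B/M\ll p^{-1/196}$ and $H\asymp p^{11/14}/N$.

By the divisor bound and orthogonality,
$$(M^2H)^2\|\rho\|_2^2\le\frac{p^{o(1)}}{p-1}\sum_\chi\Big|\sum_{u\le M^2}\chi(u)\Big|^2\Big|\sum_{h\le H}\chi^2(h)\Big|^2\le p^{o(1)}\Big(\frac{M^4H^2}p+M^2H\Big).$$
Here the two characters with $\chi^2=\chi_0$ are estimated trivially, and the others by Cauchy's inequality and (B).

The fourteenth power of the second term in Proposition 5.1 is therefore at most
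$$p^{o(1)}\Big(\frac{p^{13/2}}{N^{14}}+\frac{p^{47/7}}{M^2N^{13}}\Big).$$
Since $N\gg(MN)^{2/3}$, both denominators are $\gg(MN)^{28/3}\ge p^{47/7+28\varepsilon/3}$. As $13/2<47/7$, the lemma follows. ∎

*Proof of Corollary 4.* We use two known estimates for sums with a smooth variable.

- By completion, $\sum_{n\in I}K(bn)\ll\sqrt p\log p$ for every interval $I$ and every $b\in\mathbb F_p^*$.
- By [KMS2, Theorem 1.3], if $M,N\ge p^\varepsilon$ and $MN^2\ge p^{1+\varepsilon}$, with $M,N<p$, then for some $\delta(\varepsilon)>0$,
$$\sum_{m\le M}\sum_{n\le N}\alpha_mK(amn)\ll\|\alpha\|_2M^{1/2}Np^{-\delta}.$$

By partial summation, and after renaming $\varepsilon$, it suffices to bound $\sum_{n\le X}\Lambda(n)K(an)$. Heath-Brown's identity [IK, Proposition 13.3] expresses this as $O(1)$ sums of $K(an_1\cdots n_j)$ over $n_1\cdots n_j\le X$, with $j\le8$. The weight on each variable is $1$, $\log$, or the Möbius function restricted to $[1,X^{1/4}]$.

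Split each variable into ranges $[Y_i,(1+\omega)Y_i)$, where $\omega$ is a small negative power of $p$, and put $Z=\prod_i Y_i$. The boxes that cross the boundary $n_1\cdots n_j=X$, together with those having $Z<Xp^{-\varepsilon/2}$, contribute at most $(\omega+p^{-\varepsilon/2})Xp^{o(1)}$.

There remain $O(\omega^{-8}\log^8p)$ full boxes, each with $p^{x_0+\varepsilon/2}\le Z\le X$. We show that each contributes $O(Zp^{-\delta_1})$, where $\delta_1>0$ is small and depends only on $\varepsilon$. Choosing $\omega=p^{-\delta_1/10}$ then finishes the proof.

If some subproduct of the $Y_i$ lies in $[p^{1/100},Z^{1/3}]$, group the corresponding variables and apply Lemma 7.1.

Suppose there is no such subproduct. Then the $Y_i$ below $p^{1/100}$ have product below $p^{1/100}$, since otherwise a partial product would lie in $[p^{1/100},p^{1/50}]$. All the other $Y_i$ exceed $Z^{1/3}$, so there are at most two of them. The largest, say $N$, therefore satisfies
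$$N\ge(Zp^{-1/100})^{1/2}>p^{0.35}>X^{1/4}.$$
Its weight is thus $1$ or $\log$, and the latter is removed by partial summation.

If $N\ge p^{0.51}$, use the first estimate above. Otherwise $M=Z/N\ge p^{1/5}$ and $MN^2=ZN\ge p^{1.06}$, so the second estimate applies. ∎

### 7.2. The second moment

*Proof of Corollary 5.* We use the reduction in [BFKMM1], which is summarized in its Section 1.2. Let $W_1,W_2$ be smooth functions supported in $[1/2,2]$, with $j$-th derivatives $O_{j,\varepsilon}(p^{j\varepsilon})$. Put
$$\mathcal B=\frac1{\sqrt{MN}}\sum_{m,n}\lambda_f(m)\lambda_g(n)W_1\Big(\frac mM\Big)W_2\Big(\frac nN\Big)\Big(\mathbf 1_{m\equiv\pm n\ (p),\ m\ne n}-\frac1p\Big).$$
By that reduction, it suffices to prove $|\mathcal B|\le p^{-1/36+o(1)}$ for $1\le M\le N$ and $MN\le p^{2+o(1)}$. We suppress factors $p^{o(1)}$ in the rest of the proof.

With $\theta=7/64$, the trivial estimate and the shifted convolution bound [BFKMM1, Theorem 3.2] read
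$$\mathcal B\ll\frac{N^\theta\sqrt{MN}}p,\qquad\mathcal B\ll\Big(\frac N{pM}\Big)^{1/4}+\Big(\frac N{pM}\Big)^{1/2}+p^{-1/2+\theta}.$$
The second bound suffices if $N/M\le p^{8/9}$, so assume $N/M>p^{8/9}$. If also $N\le p^{19/18}$, then $M\le p^{1/6}$, and the first bound gives $\mathcal B\ll p^{-1/4}$.

In the remaining case put $N^*=p^2/N$. Then
$$N^*\le p^{17/18},\qquad MN^*\le p^{10/9},\qquad M\ll N^*,\qquad\text{and hence}\quad M\ll p^{5/9}.$$
The condition $m\ne n$ is now automatic. Detect the congruence with additive characters; the trivial character cancels the term $1/p$. Voronoi summation in $n$, as in [BFKMM1], turns $\mathcal B$ into at most two sums
$$\frac1{\sqrt{pMN^*}}\sum_{m,n}\lambda_f(m)\lambda_g(n)W_1\Big(\frac mM\Big)\widetilde W\Big(\frac n{N^*}\Big)K(\pm mn).$$
Here $\widetilde W\ll1$, and the terms with $n>p^{o(1)}N^*$ are negligible.

The Rankin–Selberg bound $\sum_{n\le x}|\lambda(n)|^2\ll x$ and Theorem 2 give
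$$\sqrt p\,|\mathcal B|\ll(N^*)^{1/2}+M^{1/8}(MN^*)^{1/4}p^{1/8}+M^{1/4}p^{5/16}+M^{1/2}p^{3/16}\ll p^{17/36}.$$
Hence $\mathcal B\ll p^{-1/36}$. ∎

## References

[ACZ] A. Ayyad, T. Cochrane, Z. Zheng, *The congruence $x_1x_2\equiv x_3x_4\pmod p$, the equation $x_1x_2=x_3x_4$, and mean values of character sums*, J. Number Theory 59 (1996), 398–413.

[BS] W. Banks, I. Shparlinski, *Congruences with intervals and arbitrary sets*, arXiv:1907.03943.

[BFKMM1] V. Blomer, É. Fouvry, E. Kowalski, Ph. Michel, D. Milićević, *On moments of twisted $L$-functions*, Amer. J. Math. 139 (2017); arXiv:1411.4467.

[BFKMM2] V. Blomer, É. Fouvry, E. Kowalski, Ph. Michel, D. Milićević, *Some applications of smooth bilinear forms with Kloosterman sums*, arXiv:1604.07664.

[BP] V. Blomer, A. Pascadi, *Bilinear forms with Kloosterman sums via quadratic characters*, arXiv:2607.24311.

[FKM1] É. Fouvry, E. Kowalski, Ph. Michel, *Algebraic trace functions over the primes*, Duke Math. J. 163 (2014).

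[FKM2] É. Fouvry, E. Kowalski, Ph. Michel, *A study in sums of products*, Philos. Trans. Roy. Soc. A 373 (2015); arXiv:1405.2293.

[FKMS] É. Fouvry, E. Kowalski, Ph. Michel, W. Sawin, *Bilinear forms with trace functions*, arXiv:2511.09459.

[HP] D. R. Heath-Brown, L. B. Pierce, *Burgess bounds for short mixed character sums*, J. London Math. Soc. 91 (2015).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, American Mathematical Society, 2004.

[KMS1] E. Kowalski, Ph. Michel, W. Sawin, *Bilinear forms with Kloosterman sums and applications*, Ann. of Math. 186 (2017); arXiv:1511.01636.

[KMS2] E. Kowalski, Ph. Michel, W. Sawin, *Stratification and averaging for exponential sums: bilinear forms with generalized Kloosterman sums*, arXiv:1802.09849.

[P] A. Pascadi, *Non-abelian amplification and bilinear forms with Kloosterman sums*, arXiv:2511.08445.
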